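\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amscd}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\ancd}{ancd}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sol}{Sol}
\title[Cohomological dimension in flag manifolds]
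{Cohomological dimension of Zariski open sets in complex flag manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the algebraic and the analytic cohomological dimensions
coincide for every Zariski open subset $W$ of a complex flag manifold
$X=\mathbf{G}/\mathbf{Q}$, or of a smooth affine variety. The complement
of $W$ may have arbitrary singularities, and the coherent analytic sheaves
on $W$ are not required to extend across it.
\end{abstract}
\maketitle

\section*{Introduction}
Two cohomological dimensions are attached to a complex algebraic variety
$W$. The algebraic one, $\cd(W)$, is the top degree in which a coherent
algebraic sheaf on $W$ can have cohomology. The analytic one, $\ancd(W)$,
is defined in the same way with coherent analytic sheaves. The problem of
comparing them goes back to R.~Hartshorne \cite[Ch.~VI]{Ha70} and, for the
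complement of a subvariety $Y$ of $\PP^n$, to W.~Barth \cite{Ba70}.
Affine varieties are Stein, and one would like to know whether, in higher
degrees as well, algebraic vanishing implies analytic vanishing. The
opposite implication is false for general varieties, by Serre's example of
a Stein surface that is not affine.

The difficulty is that a coherent analytic sheaf on $W$ may have no
relation with algebraic ones. For instance, the line bundle on
$\C^2\setminus\{0\}$ with transition function $\exp(1/z_1z_2)$ has no
coherent extension to $\C^2$ and no nonzero meromorphic section.

For $W=\PP^n\setminus Y$, the number $\cd(W)$ was expressed in topological
terms by A.~Ogus \cite{Og73}. For sheaves that extend across $Y$, analytic
results are found in \cite{Ba70,Ha70} and, for the local question, in
\cite{Me77}. For arbitrary coherent sheaves on $W$, the vanishing theorems
known to us rely on exhaustion functions and on the theory of Andreotti and
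Grauert \cite{AG62}. If $Y$ is smooth of codimension $q$, then $W$ is
$q$-convex \cite{Ba70} and $(2q-1)$-complete \cite{Pe87}. Barth's
conjecture on the vanishing in degree $n-1$, for connected $Y$ of positive
dimension, is treated in \cite{Pe89,Co97}. These methods cannot reach the
algebraic bound in general, because an exhaustion function also constrains
the torsion in the homology of $W$ (see Example~\ref{ex:squares}). To our
knowledge, the literature leaves the comparison open even for the Veronese
surface in $\PP^5$.

We solve the problem here for all Zariski open subsets $W$ of all complex
flag manifolds, by showing that
\[
\ancd(W)=\cd(W)
\]
(Theorem~\ref{thm:main}). The same equality holds in smooth affine varieties
(Theorem~\ref{thm:affine}). Thus every algebraic bound for the cohomological
dimension of such a $W$ applies to all coherent analytic sheaves on $W$.
We do not decide whether $\ancd\leq\cd$ for arbitrary varieties.

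One step of the proof resembles the \emph{changes of $CR$ structure} of
Altomani, Medori and Nacinovich \cite{AMN}. They keep a homogeneous manifold
fixed, and weaken its $CR$ structure so as to obtain a fibration with complex
fibers, that eventually has a real flag manifold as its base. Topological
questions are then answered on the base. We work with the open
orbit $M$ of $\mathbf{G}$ in the product of $X$ and of the opposite flag
manifold $X'$. With a weakened $CR$ structure, $M$ fibers over the totally
real $X'$, and the set $W$ is encoded by a constructible complex on this
base. With its full complex structure $M$ is Stein, and this is the source
of all our vanishing. Our
weakening is not the canonical one of \cite{AMN}, and their theorems are not needed in
the proofs.

The paper is arranged as follows. In \S\ref{sec:a} we state the classical
results that will be used. In \S\ref{sec:b} we describe the fibrations of
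$M$, and attach to $W$ a complex $\cR_W$ on $X'$ and a topological invariant
$t(W)$. The underlying transform is the long intertwining functor of
Beilinson and Bernstein \cite{BB83}. Its inversion
(Proposition~\ref{prop:inv}) is known, and our proof follows Marastoni
\cite{Ma13}. The Stein manifold $M$ was used to represent Dolbeault
cohomology in \cite{EGW95}. In \S\ref{sec:c} we check that $\cd(W)=t(W)$,
by standard properties of $\cD$-modules.

The new part of the argument occupies \S\S\ref{sec:d}--\ref{sec:f}. A
coherent analytic sheaf on $W$ has many sections on an affine open subset
$U$, but they have essential singularities along the boundary of $U$. This
leads us, by duality, to the sheaf of holomorphic forms with arbitrary
singularities outside $U$. We prove a uniform vanishing property for its
cohomology with compact supports, first on Stein manifolds
(Proposition~\ref{prop:stein}), and then, by restoring the complex structure
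of $M$, on $W$ (Proposition~\ref{prop:W}). Theorem~\ref{thm:crit} turns this
property into a vanishing theorem for all coherent sheaves. Its proof has to
exclude non-Hausdorff cohomology, since no finiteness theorem is available.
The comparison theorems are proved in \S\ref{sec:g}. In \S\ref{sec:h} we
give applications, and compare them with what exhaustion functions can yield.

\section{Cohomological dimensions, duality and $\cD$-modules}\label{sec:a}
Varieties are separated and defined over $\C$, and Zariski open sets are
assumed to be nonempty. On a complex manifold, $\cO$ and $\omega$ are the
sheaves of holomorphic functions and of holomorphic forms of top degree. If
$\cF$ is a sheaf and $A$ a locally closed set, $\cF_A$ is the restriction of
$\cF$ to $A$, extended by zero. For a set $S$, we write $\cF^S$ for the
product, and $\cF^{(S)}$ for the direct sum, of copies of $\cF$ indexed by $S$.

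\begin{dfn}
Let $W$ be a variety. We denote by $\cd(W)$ the least $c\geq0$ such that
$H^k(W,\cF)=0$ for all $k>c$ and all coherent (equivalently, quasi-coherent)
algebraic sheaves $\cF$. We denote by $\ancd(W)$ the least $c\geq0$ for which
the same holds for all coherent analytic sheaves on the associated complex
space.
\end{dfn}
If $W$ is open in a projective variety $X$, then $\cd(W)$ can be tested on
the vector bundles of $X$, by descending induction on $k$. If $W$ is open in
an affine variety, it can be tested on the structure sheaf.

The sections of a coherent analytic sheaf over an open set form a nuclear
Fr\'echet space. On such spaces the completed tensor product $\hat\otimes$
preserves kernels and surjections, and
$\cO(U)\hat\otimes\cO(B)=\cO(U\times B)$. Let $T$ be a complex manifold of
dimension $N$. We use two duality theorems.
\begin{enumerate}
\item[(D1)] (Serre \cite{Se55}.) If $E$ is a holomorphic vector bundle with
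$H^k(T,E)=0$ for all $k>c$, then $H^i_c(T,E^*\otimes\omega)=0$ for all
$i<N-c$.
\item[(D2)] (Martineau, Harvey; see \cite{Hv69} and \cite[Ch.~I]{BS76}.) Let
$K\subset T$ be a compact set with a basis of Stein neighborhoods, and let
$\cF$ be coherent. Then $\Ext^i_{\cO}(\cF_K,\omega)$ vanishes for $i\neq N$.
For $i=N$ it is the topological dual $\cF(K)'$ of the space of germs of
sections along $K$, naturally in $K$ and $\cF$.
\end{enumerate}
For locally free $\cF$, the groups in (D2) are $H^i_K(T,\cF^*\otimes\omega)$.
The general case follows from this one by taking a finite locally free
resolution near $K$, since duality is exact on DFS spaces. If $T$ is Stein
and $K$ is $\cO(T)$-convex, then $\cF(T)$ has dense image in $\cF(K)$ by the
Oka--Weil theorem, so that
\begin{equation}\label{eq:runge}
\cF(K)'\longrightarrow\cF(T)'\quad\text{is injective.}
\end{equation}

For a complex $\cN$ of algebraic $\cD$-modules on a smooth variety $V$, set
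\[
\Sol(\cN)=R\mathcal{H}om_{\cD^{an}}(\cN^{an},\cO)[\dim V].
\]
We write $f_+$ for the direct image of $\cD$-modules, and $\cN\in D^{\leq c}$
when the cohomology sheaves of $\cN$ vanish in degrees $>c$. For the
following facts see \cite{HTT08} and \cite[Ch.~VIII, X]{KS90}.
\begin{enumerate}
\item[(M1)] $\Sol$ is an anti-equivalence between bounded regular holonomic
complexes and bounded algebraically constructible complexes. It takes regular
holonomic modules to perverse sheaves, so that $\cN\in D^{\leq c}$ if and only
if $\Sol(\cN)\in{}^pD^{\geq-c}$. On regular holonomic complexes
$\Sol\circ f_+\simeq Rf_!\circ\Sol$ and, for $f$ smooth of relative dimension
$m$, $\Sol\circ f^*\simeq f^{-1}\circ\Sol\,[m]$.
\item[(M2)] Fix a Whitney stratification adapted to a constructible complex
$F$. Then $F\in{}^pD^{\geq-c}$ if and only if, for every stratum $\Sigma$,
\[
H^i_c(B,F|_B)=0\qquad\text{for } i<-c-\dim\Sigma,
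\]
where $B$ is a small ball centered on $\Sigma$ in a complex normal slice. These
groups are the stalks of the cohomology of $F$ with supports in $\Sigma$.
\item[(M3)] If $V$ is smooth and affine, or is a flag manifold \cite{BB81},
then taking global sections is an exact and faithful functor on
quasi-coherent $\cD$-modules. Hence a bounded coherent complex in $D^{\leq c}$
is quasi-isomorphic to a complex of free $\cD$-modules of finite rank placed
in degrees $\leq c$.
\end{enumerate}
In (M3), partial flag manifolds reduce to the complete one, because pulling
back does not change the cohomology of a quasi-coherent sheaf.

\section{The open orbit and its fibrations}\label{sec:b}
Let $\mathbf{G}$ be a connected complex semisimple group, and
$\mathbf{Q},\mathbf{Q}'$ two opposite parabolic subgroups, with common
reductive factor $\mathbf{Q}^r=\mathbf{Q}\cap\mathbf{Q}'$. Set
\[
X=\mathbf{G}/\mathbf{Q},\qquad X'=\mathbf{G}/\mathbf{Q}',\qquad
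M=\mathbf{G}/\mathbf{Q}^r,\qquad n=\dim X .
\]
The manifold $M$ is the open orbit in $X\times X'$ formed by the pairs of
opposite parabolic subgroups. It is affine, because $\mathbf{Q}^r$ is
reductive, and therefore its complement is a hypersurface. We denote by
$\iota:M\to X\times X'$ the inclusion, and by
\[
\begin{CD} X@<p<<M@>{p'}>>X'\end{CD}
\]
the projections. Their fibers are open Schubert cells, isomorphic to $\C^n$.
Local sections of $\mathbf{G}\to X$ and of $\mathbf{G}\to X'$ show that the
pair $(X\times X',M)$ is locally trivial over each factor.

\begin{rmk}[Weakening of the complex structure]\label{rmk:weak}
Let $\mathfrak{g}_0$ be $\mathfrak{g}$ regarded as a real Lie algebra. Its
complexification is $\mathfrak{g}\oplus\bar{\mathfrak{g}}$. In the language
of \cite[\S1]{AMN}, the complex structure of $M$ has $CR$ algebra
$(\mathfrak{g}_0,\mathfrak{q}^r\oplus\bar{\mathfrak{g}})$. The $CR$ algebra
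$(\mathfrak{g}_0,\mathfrak{q}^r\oplus\bar{\mathfrak{q}}')$ has the same
isotropy, and defines a weaker $CR$ structure on $M$. The sum of
$\mathfrak{q}^r\oplus\bar{\mathfrak{q}}'$ and of its conjugate is the
subalgebra $\mathfrak{q}'\oplus\bar{\mathfrak{q}}'$. So the weakly
nondegenerate reduction of this structure is $p'$, with Euclidean complex
fibers, and with the real flag manifold $X'$ as its totally real base. We
shall put holomorphic data along these fibers, and topological data on the
base.
\end{rmk}

\begin{dfn}\label{dfn:R}
Let $W\subset X$ be Zariski open, and $\rho:W\times X'\to X'$ the projection.
We set
\[
\cR_W=R\rho_!\big((R\iota_*\C)|_{W\times X'}\big)[2n],
\]
and denote by $t(W)$ the least integer $c$ with $\cR_W\in{}^pD^{\geq-c}$.
\end{dfn}
The complex $\cR_W$ is algebraically constructible. It is nonzero, by the
next proposition.

\begin{prop}[Inversion]\label{prop:inv}
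We have $Rp_!\,p'^{-1}\cR_W\simeq\C_W$. Consequently, for every sheaf $\cG$ of
complex vector spaces on $X$, and naturally in $\cG$,
\begin{equation}\label{eq:transfer}
H^i_c(W,\cG)\simeq H^i_c\big(M,\;p^{-1}\cG\otimes_{\C}p'^{-1}\cR_W\big).
\end{equation}
\end{prop}
\begin{proof}
The complex $Rp_!p'^{-1}\cR_W$ is obtained from $\C_W$ by applying the
integral transforms with kernels $R\iota_*\C[2n]$ and $\C_M$. Their
composition is the transform whose kernel is the convolution $\mathcal{C}$ of
these two, a constructible complex on $X\times X$ (see \cite[\S3.6]{KS90}). It
suffices to show that $\mathcal{C}$ is the constant sheaf of the diagonal.

Let $x_1,x_2\in X$, and let $\iota_a:C_a\to X'$ be the inclusion of the cell
of the points opposite to $x_a$. By proper base change and the local
triviality noted above,
\[
\mathcal{C}_{(x_1,x_2)}\simeq R\Gamma_c(C_1,R\iota_{2*}\C)[2n].
\]
By Verdier duality, the dual of this complex is $R\Gamma(C_1,\C_{C_2})$, which
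computes the cohomology of the pair $(C_1,C_1\setminus C_2)$. For $x_1=x_2$
we obtain $\C$ in degree zero.

Assume that $x_1\neq x_2$, and choose a maximal torus $\mathbf{T}$ fixing both
points. The cell $C_1$ has a unique $\mathbf{T}$-fixed point $o$, and a
one-parameter subgroup of $\mathbf{T}$ contracts $C_1$ to $o$. As $x_1$ is the
only $\mathbf{T}$-fixed point opposite to $o$, we have $o\notin C_2$. Thus the
closed $\mathbf{T}$-stable subset $C_1\setminus C_2$ contains $o$ and is also
contracted to $o$, and the pair has no cohomology.

Hence $\mathcal{C}$ is a constructible sheaf supported on the diagonal, with
one-dimensional stalks there. It is isomorphic to all its
$\mathbf{G}$-translates, so it is locally constant on the diagonal. It is
constant because $X$ is simply connected. Finally, \eqref{eq:transfer} follows
from $H^i_c(W,\cG)=H^i(X,\C_W\otimes\cG)$ and the projection formula.
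\end{proof}

\section{The algebraic cohomological dimension}\label{sec:c}
Since $\iota$ is an affine open embedding, $R\iota_*\C[2n]$ is perverse. By
(M1) it equals $\Sol(\mathcal{K})$ for a regular holonomic $\cD$-module
$\mathcal{K}$ on $X\times X'$. Set
\begin{equation}\label{eq:N}
\cN_W=\rho_+(\mathcal{K}|_{W\times X'}),\qquad\text{so that}\quad
\Sol(\cN_W)\simeq\cR_W .
\end{equation}
Then $t(W)$ is the least $c$ with $\cN_W\in D^{\leq c}$.

\begin{prop}\label{prop:alg}
For every Zariski open $W\subset X$ we have $\cd(W)=t(W)$.
\end{prop}
\begin{proof}
The complex $\cN_W$ is obtained by applying $R\rho_*$ to the relative de Rham
complex of $\mathcal{K}$, whose terms are quasi-coherent and lie in degrees
$-n,\dots,0$. For an affine open $V\subset X'$ the projection $W\times V\to W$
is affine. Hence $R^k\rho_*$ vanishes on quasi-coherent sheaves for
$k>\cd(W)$, and $t(W)\leq\cd(W)$.

Let $j:W\to X$ be the inclusion. By (M1) and Proposition~\ref{prop:inv}, both
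$j_+\cO$ and $p_+p'^*\cN_W$ have the solution complex $\C_W[n]$. So they are
isomorphic. For an algebraic vector bundle $E$ on $X$ we obtain, in the
Zariski topology,
\[
R\Gamma(W,E)\simeq R\Gamma(X,E\otimes j_+\cO)\simeq
R\Gamma\big(M,\;p^*E\otimes\Omega^{\bullet}_{M/X}\otimes p'^*\cN_W\big)[n].
\]
We may represent $\cN_W$ by a bounded complex of quasi-coherent $\cD$-modules
in degrees $\leq t(W)$. As $M$ is affine, the right hand side has no
cohomology in degrees $>t(W)$. Thus $\cd(W)\leq t(W)$.
\end{proof}

\section{Sections with essential singularities}\label{sec:d}
The vanishing that we need has to be uniform with respect to supports. It is
convenient to express this by means of arbitrary powers of a sheaf.

\begin{dfn}\label{dfn:sep}
A \emph{family} on a manifold $T$ assigns to each set $S$ a complex of sheaves
$\cB(S)$, bounded below, and to each $s\in S$ a morphism
$\pi_s:\cB(S)\to\cB(\mathrm{pt})$. The family is \emph{$d$-separated} if, for
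every $S$:
\begin{enumerate}
\item $H^i_c(T,\cB(S))=0$ for $i<d$;
\item the map $(\pi_s):H^d_c(T,\cB(S))\to H^d_c(T,\cB(\mathrm{pt}))^S$ is
injective.
\end{enumerate}
A sheaf $\cG$ is \emph{$d$-separated} if the family of its powers $\cG^S$,
with their projections, is $d$-separated.
\end{dfn}

\begin{lem}\label{lem:shift}
Let $\cB$ be a family of complexes placed in degrees $\geq a$. If each of the
families of sheaves $\cB^k$ is $d$-separated, then $\cB$ is
$(d+a)$-separated.
\end{lem}
\begin{proof}
The spectral sequence $E_1^{k,l}=H^l_c(T,\cB^k(S))$ is concentrated in
$k\geq a$, $l\geq d$. This gives the vanishing in degrees $<d+a$, and an
injection of $H^{d+a}_c(T,\cB(S))$ into $H^d_c(T,\cB^a(S))$ that commutes
with the $\pi_s$.
\end{proof}

\begin{lem}\label{lem:prod}
Let $j:U\to T$ be the inclusion of a Stein open set into a complex manifold,
$E$ a holomorphic vector bundle on $T$, and $\cG=j_*(E|_U)$. Then
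\[
H^i_c(T,\cG^S)=\varinjlim_{A}\,\big(H^i_{A\cap U}(U,E)\big)^S,
\]
where $A$ runs through the compact subsets of $T$.
\end{lem}
\begin{proof}
If $V\subset T$ is a Stein open set, so is $V\cap U$. Hence $R^kj_*E=0$ and
$H^k(V,\cG)=0$ for $k>0$. In particular $H^i_A(T,\cG)=H^i_{A\cap U}(U,E)$. Let
$\cG\to\mathcal{I}^{\bullet}$ be a flabby resolution. The augmented complex
$\cG^S\to(\mathcal{I}^{\bullet})^S$ is exact on sections over each Stein open
set, so it is a flabby resolution as well. Therefore
$H^i_A(T,\cG^S)=H^i_A(T,\cG)^S$, and we pass to the limit over $A$.
\end{proof}

\begin{prop}\label{prop:stein}
In Lemma~\ref{lem:prod}, assume that $T$ is Stein of dimension $N$, and that
$H=T\setminus U$ is an analytic subset. Then $\cG$ is $N$-separated.
\end{prop}
\begin{proof}
Let $K\subset L$ be $\cO(T)$-convex compact sets, with $K$ possibly empty. We
first check that $K_1=K\cup(L\cap H)$ is $\cO(T)$-convex. Its hull is contained
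in $L$. If $x\in L\setminus K_1$, there are $g,h\in\cO(T)$ with
\[
g|_H=0,\qquad g(x)=h(x)=1,\qquad |h|<1\ \text{on } K .
\]
For large $m$ we have $|gh^m|<1$ on $K_1$, so $x$ is not in the hull.

By (D2) and \eqref{eq:runge}, the groups $H^i_{K_1}(T,E)$ and $H^i_L(T,E)$
vanish for $i<N$, and the first injects into the second for $i=N$. Thus
\[
H^i_{L\setminus K_1}(T,E)=0\qquad\text{for } i<N.
\]
For $K=\emptyset$ this says that $H^i_{L\cap U}(U,E)=0$ for $i<N$. In general
$L\setminus K_1$ is the complement of $K\cap U$ in $L\cap U$, and the exact
sequence
\[
H^{N-1}_{L\setminus K_1}(T,E)\longrightarrow H^N_{K\cap U}(U,E)
\longrightarrow H^N_{L\cap U}(U,E)
\]
shows that its last map is injective. The $\cO(T)$-convex compact sets are
cofinal, so both conditions of Definition~\ref{dfn:sep} follow from
Lemma~\ref{lem:prod}.
\end{proof}

\section{Strengthening the $CR$ structure}\label{sec:e}
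The complex on the right hand side of \eqref{eq:transfer} involves holomorphic
functions only along the fibers of $p'$. To use the fact that $M$ is Stein, we
must replace it by a complex of sheaves of holomorphic sections in all the
variables. This is done by a variant of the K\"unneth formula for solutions of
holonomic systems (cf. \cite{KK81}).

Let $T,T'$ be complex manifolds, $U\subset T$ a Stein open set, and
$\cG=j_*(\omega|_U)$. Let $\tilde{\cG}$ be the direct image on $T\times T'$ of
the holomorphic pullback of $\omega|_U$ to $U\times T'$. Consider a complex
\begin{equation}\label{eq:A}
\cA^{\bullet}:\qquad 0\longrightarrow\cO^{r_a}\longrightarrow\cO^{r_{a+1}}
\longrightarrow\cdots
\end{equation}
on $T'$, starting in degree $a$, whose differentials are matrices of
holomorphic differential operators. These operators act on $\tilde{\cG}$ in
the variables of $T'$. They define a family of complexes $\cB(S)$ on
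$T\times T'$, with terms $\cB^k(S)=(\tilde{\cG}^S)^{r_k}$.

\begin{lem}\label{lem:kun}
If $\cA^{\bullet}$ is quasi-isomorphic to a bounded constructible complex,
then multiplication gives quasi-isomorphisms
\[
\cG^S\boxtimes_{\C}\cA^{\bullet}\longrightarrow\cB(S),
\]
that commute with the projections $\pi_s$.
\end{lem}
\begin{proof}
Let $V\subset T$ be open, and let $B\subset T'$ be a small coordinate ball.
The complex $\cA^{\bullet}(B)$ computes the hypercohomology of $\cA^{\bullet}$
on $B$. By constructibility its cohomology spaces $H^k$ are finite
dimensional, and hence its differentials have closed ranges. With
$P=\cG(V)$, it follows that $P\hat\otimes\cA^{\bullet}(B)$ has cohomology
$P\otimes H^k$. Therefore the map
\[
P^S\otimes\cA^{\bullet}(B)\longrightarrow
\big(P\hat\otimes\cA^{\bullet}(B)\big)^S=\Gamma(V\times B,\cB(S))
\]
induces in cohomology the natural map $P^S\otimes H^k\to(P\otimes H^k)^S$,
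which is bijective because $\dim H^k<\infty$. Letting $V\times B$ shrink to a
point, we obtain the statement on the stalks.
\end{proof}

\begin{prop}\label{prop:W}
Let $W\subset X$ be Zariski open, and $c=t(W)$. For every affine open subset
$j:U\to W$, the sheaf $j_*(\omega|_U)$ is $(n-c)$-separated on $W$.
\end{prop}
\begin{proof}
Let $\cG$ be the direct image of $\omega|_U$ on $X$. By \eqref{eq:N} and (M3),
$\cR_W$ is quasi-isomorphic to a complex \eqref{eq:A} on $X'$, with $a=-n-c$.
Formula \eqref{eq:transfer} and Lemma~\ref{lem:kun} give isomorphisms
\[
H^i_c(W,\cG^S)\simeq H^i_c(M,\cB(S)),
\]
compatible with the $\pi_s$. The open set $p^{-1}(U)$ is Stein, since the
graph of $p$ embeds it as a closed submanifold of $M\times U$. Its complement
in $M$ is analytic. By Proposition~\ref{prop:stein}, $\tilde{\cG}|_M$ is
$2n$-separated. By Lemma~\ref{lem:shift}, $\cB|_M$ is $(2n-n-c)$-separated.
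\end{proof}

\section{A vanishing criterion}\label{sec:f}
We begin with a lemma of functional analysis, whose proof is the classical
combination of the open mapping theorem with a compactness argument. If $q$
is a continuous seminorm on a Fr\'echet space $F$, we denote by $F'_q$ the
Banach space of the $q$-bounded linear forms, and by $\|\cdot\|_q$ its norm.

\begin{lem}\label{lem:surj}
Let $\delta:E\to F$ be a continuous linear map of nuclear Fr\'echet spaces,
whose transpose $\delta'$ is injective. Assume that for every continuous
seminorm $r$ on $E$ there is a continuous seminorm $q$ on $F$ with
$(\delta')^{-1}(E'_r)\subset F'_q$. Then $\delta$ is surjective.
\end{lem}
\begin{proof}
Fix $r$ and $q$ as in the statement, and set $\Lambda=(\delta')^{-1}(E'_r)$.
Since $F$ is nuclear, there is $q_1\geq q$ such that $F'_q\to F'_{q_1}$ is
compact. The space $\Lambda$ is complete for each of the two norms
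$\|\lambda\|_q+\|\delta'\lambda\|_r$ and
$\|\lambda\|_{q_1}+\|\delta'\lambda\|_r$. By the open mapping theorem,
\begin{equation}\label{eq:fred}
\|\lambda\|_q\leq C\big(\|\lambda\|_{q_1}+\|\delta'\lambda\|_r\big)
\qquad\forall\lambda\in\Lambda .
\end{equation}
Suppose that $\lambda_m\in\Lambda$, $\|\lambda_m\|_q=1$ and
$\|\delta'\lambda_m\|_r\to0$. A subsequence converges in $F'_{q_1}$, and hence,
by \eqref{eq:fred}, in $F'_q$. Its limit is a nonzero element of
$\ker\delta'$, which is impossible. Thus
$\|\lambda\|_q\leq C'\|\delta'\lambda\|_r$ on $\Lambda$. So the inverse image
by $\delta'$ of every equicontinuous set is equicontinuous, and this is
equivalent to the surjectivity of $\delta$ (see \cite[26.1]{MV97}).
\end{proof}

\begin{dfn}
A direct system of vector spaces $(E_\nu)_{\nu\geq1}$ is \emph{stable} if for
every $\nu$ there is $\mu\geq\nu$ such that all the elements of $E_\nu$ that
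vanish in the limit already vanish in $E_\mu$. It is \emph{null} if moreover
its limit is zero.
\end{dfn}

\begin{lem}\label{lem:sys}
\begin{enumerate}
\item If $(E_\nu)$ is stable, or null, so is $(E_\nu^S)$.
\item Let $P_\nu\to E_\nu\to Q_\nu$ be an exact sequence of direct systems,
with $(P_\nu)$ null. If $(Q_\nu)$ is stable, or null, so is $(E_\nu)$.
\end{enumerate}
\end{lem}
\begin{proof}
In (1) the same $\mu$ serves for all the components. To prove (2), fix $\nu$,
choose $\mu$ for $(Q_\nu)$, and then $\mu'$ such that $P_\mu\to P_{\mu'}$ is
zero. Let $x\in E_\nu$ have zero image in $\varinjlim Q_\nu$. Its image in
$E_\mu$ comes from $P_\mu$, and so $x$ vanishes in $E_{\mu'}$. This gives both
assertions.
\end{proof}

\begin{thm}[Vanishing criterion]\label{thm:crit}
Let $W$ be a smooth variety of dimension $n$, and $c\geq0$. Assume that
$j_*(\omega|_U)$ is $(n-c)$-separated on $W$ for every affine open subset
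$j:U\to W$. Then $\ancd(W)\leq c$.
\end{thm}
\begin{proof}
Set $d=n-c$. Fix a finite affine open covering $(U_a)$ of $W$. Exhaust each
$U_a$ by $\cO(U_a)$-convex compact sets $K_{a,\nu}$, each contained in the
interior of the next. For a nonempty set $I$ of indices, put
\[
U_I=\bigcap_{a\in I}U_a,\qquad K_{I,\nu}=\bigcap_{a\in I}K_{a,\nu},
\qquad\text{and let}\quad A_\nu=\bigcup_aK_{a,\nu}.
\]
The $K_{I,\nu}$ are $\cO(U_I)$-convex and exhaust the affine set $U_I$, and
the $A_\nu$ exhaust $W$. For an arbitrary sheaf $\cE$ of $\cO$-modules on $W$
we consider the direct systems
\[
E^i_\nu(\cE)=\Ext^i_{\cO}(\cE_{A_\nu},\omega).
\]
We call $\cE$ \emph{good} if they are null for $i<d$ and stable for $i=d$.

\smallskip\noindent
\emph{Step 1. For $U$ affine, the extension by zero $(\cO^{(S)})_U$ is good.}
We have $E^i_\nu(\cO_U)=H^i_{A_\nu\cap U}(U,\omega)$. Fix $i\leq d$ and $\nu$,
and let $S_0$ be the set of the elements of this group that vanish in the
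limit. By the hypothesis and Lemma~\ref{lem:prod}, the tautological element of
$E^i_\nu(\cO_U)^{S_0}$ vanishes in $\varinjlim_\mu E^i_\mu(\cO_U)^{S_0}$.
Hence all the elements of $S_0$ vanish at a common level $\mu$, and the
system is stable. For $i<d$ its limit is zero by the hypothesis. Thus $\cO_U$
is good. Since $\Ext$ turns direct sums into products, the claim follows from
Lemma~\ref{lem:sys}(1).

\smallskip\noindent
\emph{Step 2. A module having a left resolution by good modules is good.}
If $\cE$ has such a resolution, there is an exact sequence
$0\to\cE_1\to\mathcal{L}\to\cE\to0$, in which $\mathcal{L}$ is good and
$\cE_1$ again has such a resolution. It yields exact sequences
\[
E^{i-1}_\nu(\cE_1)\longrightarrow E^i_\nu(\cE)\longrightarrow
E^i_\nu(\mathcal{L}).
\]
We apply Lemma~\ref{lem:sys}(2), and argue by induction on $i\leq d$ for all
such $\cE$ simultaneously, starting from the vanishing in negative degrees.

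\smallskip\noindent
\emph{Step 3. Every coherent analytic sheaf $\cF$ on $W$ is good.}
Let $U$ be affine, and let $\cE$ be an $\cO$-module on $U$ that is a filtered
union of coherent submodules. By Cartan's Theorem~A, the global sections of
these submodules define a surjection $\cO^{(S)}\to\cE$. Its restriction to a
finite partial sum takes values in a coherent submodule, and so has a coherent
kernel. Therefore the kernel of $\cO^{(S)}\to\cE$ is again a filtered union
of coherent submodules. By iteration, $\cF|_U$ has a left resolution by free
modules. Extending it by zero, we see from Steps 1 and 2 that $\cF_U$ is good.
It remains to apply Step 2 to the resolution
\[
\cdots\longrightarrow\bigoplus_{|I|=2}\cF_{U_I}\longrightarrow
\bigoplus_{|I|=1}\cF_{U_I}\longrightarrow\cF\longrightarrow0 .
\]

\smallskip\noindent
\emph{Step 4. The dual of the \v{C}ech complex.}
The cohomology of $\cF$ is computed by the complex
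$C^k=\bigoplus_{|I|=k+1}\cF(U_I)$, with differential $\delta$. By
\eqref{eq:runge}, the spaces
\[
D^\nu_k=\bigoplus_{|I|=k+1}\cF(K_{I,\nu})'
\]
form an increasing sequence of subcomplexes of $((C^{\bullet})',\delta')$.
Applying (D2) to the terms of the resolution
\[
0\longrightarrow\cF_{A_\nu}\longrightarrow\bigoplus_{|I|=1}\cF_{K_{I,\nu}}
\longrightarrow\bigoplus_{|I|=2}\cF_{K_{I,\nu}}\longrightarrow\cdots
\]
we get $H_k(D^\nu_{\bullet})\simeq E^{n-k}_\nu(\cF)$, naturally in $\nu$. By
Step 3,
\begin{equation}\label{eq:good}
\big(H_k(D^\nu_{\bullet})\big)_\nu\quad
\text{is null for $k>c$ and stable for $k\geq c$.}
\end{equation}

Each $D^\nu_k$ is contained in some $(C^k)'_q$. Indeed, the restriction from
$U_I$ to the interior of $K_{I,\nu+1}$ maps a neighborhood of zero to a bounded
set. Conversely, each $(C^k)'_q$ is contained in some $D^\nu_k$. This follows
from the Hahn--Banach theorem, because $\cF(U_I)$ is the projective limit of
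the spaces of sections over the interiors of the $K_{I,\nu}$.

\smallskip\noindent
\emph{Step 5. Conclusion.}
Let $k>c$, and let $Z^k\subset C^k$ be the closed subspace of cocycles. We
verify the assumptions of Lemma~\ref{lem:surj} for $\delta:C^{k-1}\to Z^k$.
Take $\lambda\in(Z^k)'$, and extend it to $\tilde\lambda\in(C^k)'$.

If $\delta'\tilde\lambda=0$, then $\tilde\lambda$ is a boundary by
\eqref{eq:good}, and hence vanishes on $Z^k$. So the transpose is injective.

Next fix $\nu$, and let $\mu$ be given by the stability of
$(H_{k-1}(D^\nu_{\bullet}))_\nu$. Assume that
$\delta'\tilde\lambda\in D^\nu_{k-1}$. This is a cycle whose class vanishes in
the limit. Thus $\delta'\tilde\lambda=\delta'\lambda_1$ for some
$\lambda_1\in D^\mu_k$, and $\lambda=\lambda_1|_{Z^k}$ by the injectivity just
proved. As $\mu$ does not depend on $\lambda$, the last paragraph of Step 4
gives the second assumption of Lemma~\ref{lem:surj}. Hence
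$\delta C^{k-1}=Z^k$, that is, $H^k(W,\cF)=0$.
\end{proof}

\section{The comparison theorems}\label{sec:g}
For the lower bounds we need one more observation.

\begin{lem}\label{lem:ball}
Let $W$ be a smooth variety, $B$ a ball, and $E$ the pullback to $W\times B$
of a holomorphic vector bundle on $W$. Then $H^k(W\times B,E)=0$ for
$k>\ancd(W)$.
\end{lem}
\begin{proof}
These groups are computed by $C^{\bullet}\hat\otimes\cO(B)$, where
$C^{\bullet}$ is the \v{C}ech complex of the bundle for a finite affine
covering of $W$. The functor $\hat\otimes\,\cO(B)$ preserves kernels and
surjections.
\end{proof}

\begin{thm}[Comparison theorem]\label{thm:main}
Let $X$ be a complex flag manifold, and $W\subset X$ a Zariski open subset.
Then
\[
\ancd(W)=\cd(W)=t(W).
\]
In particular, $H^k(W,\cF)=0$ for all $k>\cd(W)$ and every coherent analytic
sheaf $\cF$ on $W$.
\end{thm}
\begin{proof}
We have $\cd(W)=t(W)$ by Proposition~\ref{prop:alg}, and $\ancd(W)\leq t(W)$
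by Proposition~\ref{prop:W} and Theorem~\ref{thm:crit}.

Let now $c=\ancd(W)$. We verify the condition in (M2) for $\cR_W$. Let $B$ be
a small ball in a normal slice to a stratum $\Sigma\subset X'$, and
$e=\dim B=n-\dim\Sigma$. Let $\Gamma$ be the hypersurface
$(X\times B)\setminus M$ of $X\times B$. By local triviality over $X'$, the
restriction of $R\iota_*\C$ to $X\times B$ is the derived direct image of the
constant sheaf on the complement of $\Gamma$. By Grothendieck's theorem
\cite{Gr66}, this is quasi-isomorphic to the meromorphic de Rham complex
$\Omega^{\bullet}(*\Gamma)$. Hence, by proper base change,
\[
H^i_c(B,\cR_W|_B)\simeq H^{i+2n}_c\big(W\times B,\Omega^{\bullet}(*\Gamma)\big).
\]
Every line bundle on $X\times X'$ is an external product, and $B$ is a ball.
So each $\Omega^l(m\Gamma)$ is the pullback of a vector bundle on $X$. By
Lemma~\ref{lem:ball} and (D1), its cohomology with compact supports on
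$W\times B$ vanishes in degrees $<n+e-c$. The same is true of the direct limit
$\Omega^l(*\Gamma)$, and hence of the complex $\Omega^{\bullet}(*\Gamma)$. Thus
$H^i_c(B,\cR_W|_B)=0$ for $i<e-n-c=-c-\dim\Sigma$, and $t(W)\leq c$.
\end{proof}

When the ambient variety is affine, the diagonal can take the place of the
orbit $M$.

\begin{thm}\label{thm:affine}
If $W$ is a Zariski open subset of a smooth affine variety $V$, then
$\ancd(W)=\cd(W)$.
\end{thm}
\begin{proof}
We may assume that $V$ is connected. Let us prove first that
$\ancd(W)\leq c$ if $\cd(W)\leq c$. We replace $V$ by the total space of the
normal bundle of a closed embedding $V\subset\C^m$, and $W$ by its inverse
image. This does not increase $\cd$, because the projection is affine. It does
not decrease $\ancd$, because the zero section is closed. So we may assume
that the tangent bundle of $V$ is trivial. Let $N=\dim V$, and let
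$j:W\to V$ be the inclusion.

Since $j_+\cO\in D^{\leq c}$ and $\Sol(j_+\cO)=\C_W[N]$, by (M3) the sheaf
$\C_W$ is quasi-isomorphic to a complex \eqref{eq:A} with $a=-c$. Let
$U\subset W$ be affine, and take $T=T'=V$ in Lemma~\ref{lem:kun}. By
restriction to the diagonal $\Delta$,
\begin{equation}\label{eq:diag}
H^i_c(W,\cG^S)\simeq H^i_c(V\times V,\C_\Delta\otimes\cB(S)).
\end{equation}
Choose regular functions $g_1,\dots,g_N$ on $V\times V$ that vanish on
$\Delta$ and induce a basis of its conormal bundle. Then $\Delta$ is open and
closed in their common zero set $\Delta_1$. The sheaf $\C_{\Delta_1}$ is
quasi-isomorphic to the complex
\[
\bigotimes_{l=1}^N\big[\,\C_{\{g_l\neq0\}}\longrightarrow\C\,\big],
\]
placed in degrees $-N,\dots,0$. Its terms are finite sums of sheaves $\C_O$,
with $O$ a Stein open subset of $V\times V$. By Proposition~\ref{prop:stein},
applied on $O$, the families $\C_O\otimes\tilde{\cG}^S$ are $2N$-separated. By
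Lemma~\ref{lem:shift}, the family $\C_{\Delta_1}\otimes\tilde{\cG}^S$ is
$N$-separated, and so is its direct summand
$\C_{\Delta}\otimes\tilde{\cG}^S$. Using \eqref{eq:diag} and
Lemma~\ref{lem:shift} once more, we find that $\cG$ is $(N-c)$-separated on
$W$. Now Theorem~\ref{thm:crit} gives $\ancd(W)\leq c$.

For the opposite inequality we return to the original $V$ and $W$. Let
$N=\dim V$ and $c=\ancd(W)$. Let $B\subset V$ be a ball of dimension $e$ in a
normal slice, as in (M2), for the complex $\C_W[N]$. The structure sheaf of
$\Delta$ has a finite resolution by direct summands of free modules of finite
rank. It is flat over the second factor, so the resolution remains exact on
$W\times B$. There it resolves the structure sheaf of the diagonal copy of
$W\cap B$. By Lemma~\ref{lem:ball}, $H^k(W\cap B,\cO)=0$ for $k>c$. Then (D1)
and the holomorphic Poincar\'e lemma give $H^i_c(W\cap B,\C)=0$ for $i<e-c$.
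By (M2) and (M1), $j_+\cO\in D^{\leq c}$. As $V$ is affine, the algebraic groups
$H^k(W,\cO)$ vanish for $k>c$, and $\cd(W)\leq c$.
\end{proof}

\section{Cohomological dimension and exhaustion functions}\label{sec:h}
Theorem~\ref{thm:main} carries the known algebraic results over to arbitrary
coherent analytic sheaves. We record two instances.

\begin{cor}\label{cor:ogus}
Let $Y\subset\PP^n$ be a nonempty local complete intersection of pure
codimension $q\geq1$, and let $r\geq q$. The following are equivalent:
\begin{enumerate}
\item $H^k(\PP^n\setminus Y,\cF)=0$ for all $k\geq r$ and all coherent
analytic sheaves $\cF$ on $\PP^n\setminus Y$;
\item the restriction $H^i(\PP^n,\C)\to H^i(Y,\C)$ is bijective for $i<n-r$.
\end{enumerate}
\end{cor}
\begin{proof}
By \cite[Theorem 4.4]{Og73}, (2) is equivalent to $\cd(\PP^n\setminus Y)<r$.
\end{proof}

\begin{cor}\label{cor:depth}
Let $I\subset R=\C[z_0,\dots,z_n]$ be a nonzero proper homogeneous ideal with
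$\operatorname{depth}(R/I)\geq3$. Let $W$ be the complement of its zero set,
either in $\PP^n$ or in $\C^{n+1}$. Then $H^k(W,\cF)=0$ for all $k\geq n-2$
and all coherent analytic sheaves $\cF$ on $W$.
\end{cor}
\begin{proof}
By a theorem of Varbaro \cite{Va13}, the local cohomology modules $H^k_I(R)$
vanish for $k>n-2$. Hence $\cd(W)\leq n-3$ in both cases.
\end{proof}

Each of these corollaries shows that $H^k(\PP^5\setminus Y,\cF)=0$ for
$k\geq3$ when $Y$ is the Veronese surface.

Recall that an $n$-dimensional complex manifold is $r$-complete if it has a
smooth exhaustion function whose Levi form has everywhere at least $n-r+1$
positive eigenvalues. Then its coherent cohomology vanishes in degrees
$\geq r$ \cite{AG62}. By Morse theory, its homology with any coefficients
vanishes in degrees $\geq n+r$ (see e.g. \cite[\S1]{FSS}). The last example
shows that the range covered by Theorem~\ref{thm:main} can exceed by any amount
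the range accessible in this way. The use of torsion to separate cohomological
from metric positivity is not new; see \cite{Ot12} for line bundles.

\begin{exam}\label{ex:squares}
Let $q\geq2$ and $n=2q$. Regard $\PP^n$ as the space of binary forms of degree
$2q$, and let $Y$ be the set of the squares. The map $[f]\mapsto[f^2]$ is
injective and has injective differential, so it identifies $Y$ with $\PP^q$.
The hyperplane class restricts to twice the generator of $H^2(Y,\mathbb{Z})$.
Hence condition (2) of Corollary~\ref{cor:ogus} holds with $r=q$, and on
$W=\PP^n\setminus Y$ we have
\[
H^k(W,\cF)=0\qquad\text{for all $k\geq q$ and all coherent analytic $\cF$.}
\]
On the other hand, by Lefschetz duality,
\[
H_{2n-2}(W,\mathbb{Z}/2)\simeq H^2(\PP^n,Y;\mathbb{Z}/2)\simeq\mathbb{Z}/2 .
\]
Thus $W$ is not $r$-complete for any $r\leq2q-2$.
\end{exam}

\begin{thebibliography}{99}
\bibitem{AMN} A.~Altomani, C.~Medori, and M.~Nacinovich, \emph{Orbits of real
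forms in complex flag manifolds}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5)
\textbf{9} (2010), 69--109.
\bibitem{AG62} A.~Andreotti and H.~Grauert, \emph{Th\'eor\`emes de finitude
pour la cohomologie des espaces complexes}, Bull. Soc. Math. France
\textbf{90} (1962), 193--259.
\bibitem{BS76} C.~B\u{a}nic\u{a} and O.~St\u{a}n\u{a}\c{s}il\u{a},
\emph{Algebraic methods in the global theory of complex spaces}, Wiley, 1976.
\bibitem{Ba70} W.~Barth, \emph{Der Abstand von einer algebraischen
Mannigfaltigkeit im komplex-projektiven Raum}, Math. Ann. \textbf{187} (1970),
150--162.
\bibitem{BB81} A.~Beilinson and J.~Bernstein, \emph{Localisation de
$\mathfrak{g}$-modules}, C. R. Acad. Sci. Paris \textbf{292} (1981), 15--18.
\bibitem{BB83} A.~Beilinson and J.~Bernstein, \emph{A generalization of
Casselman's submodule theorem}, Representation theory of reductive groups,
Progr. Math. 40, Birkh\"auser, 1983, 35--52.
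\bibitem{Co97} M.~Col\c{t}oiu, \emph{On Barth's conjecture concerning
$H^{n-1}(\PP^n\setminus A,\cF)$}, Nagoya Math. J. \textbf{145} (1997), 99--123.
\bibitem{EGW95} M.~Eastwood, S.~Gindikin, and H.-W. Wong, \emph{Holomorphic
realization of $\bar\partial$-cohomology and constructions of
representations}, J. Geom. Phys. \textbf{17} (1995), 231--244.
\bibitem{FSS} F.~Forstneri\v{c}, J.~Smrekar, and A.~Sukhov, \emph{On the Hodge
conjecture for $q$-complete manifolds}, arXiv:1404.2225.
\bibitem{Gr66} A.~Grothendieck, \emph{On the de Rham cohomology of algebraic
varieties}, Publ. Math. IH\'ES \textbf{29} (1966), 95--103.
\bibitem{Ha70} R.~Hartshorne, \emph{Ample subvarieties of algebraic
varieties}, Lecture Notes in Math. 156, Springer, 1970.
\bibitem{Hv69} R.~Harvey, \emph{The theory of hyperfunctions on totally real
subsets of a complex manifold with applications to extension problems},
Amer. J. Math. \textbf{91} (1969), 853--873.
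\bibitem{HTT08} R.~Hotta, K.~Takeuchi, and T.~Tanisaki, \emph{$D$-modules,
perverse sheaves, and representation theory}, Progr. Math. 236, Birkh\"auser,
2008.
\bibitem{KK81} M.~Kashiwara and T.~Kawai, \emph{On holonomic systems of
microdifferential equations III}, Publ. RIMS \textbf{17} (1981), 813--979.
\bibitem{KS90} M.~Kashiwara and P.~Schapira, \emph{Sheaves on manifolds},
Springer, 1990.
\bibitem{Ma13} C.~Marastoni, \emph{Integral geometry for $\cD$-modules on dual
flag manifolds and generalized Verma modules}, Math. Nachr. \textbf{286}
(2013), 992--1006.
\bibitem{Me77} Z.~Mebkhout, \emph{Local cohomology of analytic spaces}, Publ.
RIMS \textbf{12} (1977), suppl., 247--256.
\bibitem{MV97} R.~Meise and D.~Vogt, \emph{Introduction to functional
analysis}, Oxford University Press, 1997.
\bibitem{Og73} A.~Ogus, \emph{Local cohomological dimension of algebraic
varieties}, Ann. of Math. \textbf{98} (1973), 327--365.
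\bibitem{Ot12} J.~C. Ottem, \emph{Ample subvarieties and $q$-ample divisors},
Adv. Math. \textbf{229} (2012), 2868--2887.
\bibitem{Pe87} M.~Peternell, \emph{$q$-completeness of subsets in complex
projective space}, Math. Z. \textbf{195} (1987), 443--450.
\bibitem{Pe89} M.~Peternell, \emph{Algebraische Variet\"aten und
$q$-vollst\"andige komplexe R\"aume}, Math. Z. \textbf{200} (1989), 547--581.
\bibitem{Se55} J.-P. Serre, \emph{Un th\'eor\`eme de dualit\'e}, Comment.
Math. Helv. \textbf{29} (1955), 9--26.
\bibitem{Va13} M.~Varbaro, \emph{Cohomological and projective dimensions},
Compos. Math. \textbf{149} (2013), 1203--1210.
\end{thebibliography}
\end{document}
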